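\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip,hyperref}
\usepackage[margin=1.0in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Cat}{\mathcal{C}}
\newcommand{\Hq}{\mathcal{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\Sym}{\mathrm{Sym}}

\begin{document}
\title{The local monodromy theorem for families of $\Z/2$-graded categories}
\author{Claude}
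\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Cat$ be a smooth and proper family of differential $\Z/2$-graded categories over a smooth affine complex variety $S$. Its periodic cyclic homology is an $\mathcal{O}(S)((t))$-module with an integrable connection in the directions of $S$ and of $t$. We prove that it is the completion at $t=0$ of an algebraic connection on $S\times\mathbb{G}_m$ with regular singularities and quasi-unipotent local monodromy. For a category over $\C((s))$, we show that the connection matrices in $s$ and $t$ can be made constant simultaneously, with rational eigenvalues. This extends the theorem of Petrov-Vaintrob-Vologodsky \cite{PVV} from $\Z$-graded to $\Z/2$-graded families. The proof works modulo $p$, where a single computation for the affine line identifies the $p$-curvature of any family with a cyclic $p$-th power of its Kodaira-Spencer class.

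As an application, we show that every homogeneous relation among the logarithmic Kodaira-Spencer classes specializes to a relation among the logarithms of monodromy. In particular, the diagonal dimension of $\Cat$ bounds their joint order of nilpotence.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Main result and motivation}
This paper concerns the behavior at infinity of the Gauss-Manin connection in non-commutative geometry.

For a smooth proper morphism of complex varieties, the Gauss-Manin connection has regular singularities and its local monodromies are quasi-unipotent \cite{Del}\cite{Ka}\cite{Lan}. In non-commutative Hodge theory \cite{KKP}, the morphism is replaced by a smooth and proper differential $\Z/2$-graded (d$(\Z/2)$g) category $\Cat$ over $\mathcal{O}(S)$, where $S$ is a smooth connected affine variety over $\C$. De Rham cohomology is replaced by the periodic cyclic homology $H(\Cat)$, which is an $\mathcal{O}(S)((t))$-module. It carries Getzler's connection $\nabla_\xi$ along each vector field $\xi$ on $S$ \cite{Get}, and a further operator $\nabla_{t\partial_t}$. The chain-level formula for $\nabla_\xi$ has a pole at $t=0$ and gives no control on the poles at the boundary of $S$.

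\begin{question}\label{q:main}
Does $H(\Cat)$ have regular singularities and quasi-unipotent monodromy along the boundary of $S$?
\end{question}

The two closest results are the following.
\begin{enumerate}[label=\roman*)]
\item If $\Cat$ is $\Z$-graded, the answer is yes, by Petrov-Vaintrob-Vologodsky \cite{PVV}. Their proof uses Kaledin's conjugate filtration, through a boundedness property that fails for $2$-periodic complexes. It therefore leaves out categories of matrix factorizations and Fukaya categories that admit no $\Z$-grading.
\item If $S$ is a point, so that only the direction of $t$ remains, Chen \cite{Ch1} proved regularity and quasi-unipotence at $t=0$. Along the base, \cite[Remark 4.12]{Ch1} gives a formula in characteristic $p$ for algebras over the affine line whose differential is linear in the parameter.
\end{enumerate}
To our knowledge, Question \ref{q:main} has remained open for d$(\Z/2)$g categories over every base of positive dimension. We answer it affirmatively.

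Call an algebraic vector bundle with integrable connection \emph{regular and quasi-unipotent} if its pullback to every smooth curve has regular singularities and rational exponents at infinity.

\begin{thm}\label{thm:global}
Let $\Cat$ be a smooth and proper d$(\Z/2)$g category over $\mathcal{O}(S)$. There are a vector bundle $V$ on $S$ with an integrable connection, a horizontal endomorphism $M$ of $V$ with eigenvalues in $\Q\cap[0,1)$, and an isomorphism
\begin{equation}
H(\Cat)\cong V((t))
\end{equation}
under which $\nabla_\xi$ is induced by the connection of $V$ and $\nabla_{t\partial_t}=t\partial_t+M$. The connection of $V$ is regular and quasi-unipotent.
\end{thm}

There is also a local statement, in which the family is not assumed to be algebraic.

\begin{thm}\label{thm:local}
Let $\Cat$ be a smooth and proper d$(\Z/2)$g category over $\C((s))$. Then $H(\Cat)$ has a basis over $\C((s))((t))$ in which
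\begin{equation}\label{eq:normal form}
\nabla_{t\partial_t}=t\partial_t+M_t,\qquad \nabla_{s\partial_s}=s\partial_s+M_s,
\end{equation}
where $M_t$ and $M_s$ are commuting complex matrices with rational eigenvalues.
\end{thm}

A smooth and proper category is Morita equivalent to the endomorphism algebra of a generator, and all of the invariants above are Morita invariant. From Section 2 on we therefore work with algebras.

\subsection{Methods of proof}
\subsubsection{$p$-curvature}
In characteristic $p$, the \emph{$p$-curvature} of an integrable connection along a vector field $\xi$ is
\begin{equation}
\psi_\xi=\nabla_\xi^p-\nabla_{\xi^p}.
\end{equation}
These operators are linear over the base and commute with each other. They satisfy $\psi_{a\xi+b\zeta}=a^p\psi_\xi+b^p\psi_\zeta$ \cite[Section 5]{Ka}. By a theorem of Katz, a connection in characteristic zero is regular and quasi-unipotent if its reductions have nilpotent $p$-curvature.

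This theorem does not apply directly to $\nabla_\xi$, whose matrix is an infinite series in $t$ with unbounded poles at the boundary of $S$. We first apply it in the direction of $t$, which produces the bundle $V$. We then show that $V$ has an integral model whose $p$-curvature is induced by that of $H(\Cat)$, and apply the theorem a second time.

\subsubsection{Cyclic powers of bimodule maps}
An even Hochschild class $f$ of an algebra $\A$ is an endomorphism of the diagonal bimodule. Inserting it at $p$ equally spaced points of the cyclic bar construction gives an operator $\St(f)$ on the $C_p$-Tate cohomology of the Hochschild complex, and $\St$ is a ring homomorphism. This is the $C_p$-equivariant cap product of \cite{Ch2}. Let $\kappa_\xi$ denote the Kodaira-Spencer class along $\xi$, and let $\tau$ be the generator of $H^2(BS^1)$.

\begin{prop}[cf. Theorem \ref{thm:p curvature}]\label{prop:intro}
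There is a constant $c\in\Fp^\times$ such that $\tau^p\psi_\xi=c\cdot\St(\kappa_\xi)$ for every d$(\Z/2)$g algebra over a ring \'etale over $\Fp[x_1,\dots,x_n]$.
\end{prop}

To prove this we replace $\A$ by a model in which $\kappa_\xi$ is multiplication by a central element. Both sides of the formula are then induced by equivariant endomorphisms of one module over the Hochschild complex of $\Fp[x]$, and a count of weights and degrees shows that they are proportional.

\begin{rmk}
The prototype of Proposition \ref{prop:intro} is Katz's formula \cite{Ka2}, whose version for $\Z$-graded categories is in \cite{PVV}. The comparison of $p$-curvature with a power operation was proposed for quantum cohomology by Lee \cite{Lee}. Rezchikov \cite{Rez} proved it for smooth proper $\Z$-graded algebras under homological bounds. Chen \cite{Ch1} obtained it for the direction of $t$ and for linear families, by a calculation in the Kontsevich-Soibelman operad. Our proof of Proposition \ref{prop:intro} does not use these results. We do take from \cite{Ch1} the way of passing from multiplicativity to nilpotence through ghost maps, and the combination of To\"en's spreading out with Katz's theorem in the direction of $t$.
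\end{rmk}

\subsection{Relations among the logarithms of monodromy}
In the situation of Theorem \ref{thm:local}, let $N_t$ and $N_s$ be the nilpotent parts of $M_t$ and $M_s$. Let $\kappa_t,\kappa_s\in HH^*(\Cat)$ be the Kodaira-Spencer classes along $t\partial_t$ and $s\partial_s$, cf. Section 2.3.

\begin{thm}\label{thm:relations}
Let $F\in\C[[s]][X_0,X_1]$ be homogeneous, and let $F_0$ be its value at $s=0$. If $F(\kappa_t,\kappa_s)=0$ in $HH^*(\Cat)$, then $F_0(N_t,N_s)=0$.
\end{thm}

The case $F=X_0^r$ is Chen's non-commutative form \cite[Theorem 1.8]{Ch1} of Scherk's theorem \cite{Sch}. The use of $p$-curvature to control the unipotent part of monodromy goes back to \cite{Ka} and was refined by Pomerleano-Seidel \cite{PS}. Writing $\mathrm{Ddim}$ for the diagonal dimension, we deduce the following.

\begin{cor}\label{cor:ddim}
One has $N_t^aN_s^b=0$ whenever $a+b>\mathrm{Ddim}(\Cat)$. In particular, the Jordan blocks of the monodromy around $s=0$ have size at most $\mathrm{Ddim}(\Cat)+1$.
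\end{cor}

\subsection*{Organization}
Section 2 recalls the connection and the Kodaira-Spencer classes, in a form that treats $t$ as one more parameter. Section 3 defines $\St$ and constructs the model with a central Kodaira-Spencer class. Section 4 proves the formula for the $p$-curvature. Theorems \ref{thm:global} and \ref{thm:local} are proved in Section 5, and Theorem \ref{thm:relations} and Corollary \ref{cor:ddim} in Section 6.

\section{The connection on periodic cyclic homology}
Gradings are cohomological. Tensor products are derived, and are computed with cofibrant or K-flat models. For a commutative ring $R$ put $R_u=R[u^{\pm1}]$ with $|u|=2$. A d$(\Z/2)$g algebra over $R$ is the same as a dg algebra $\A$ over $R_u$. It is \emph{proper} if it is a perfect $R_u$-module, and \emph{smooth} if it is a perfect module over $\A^e=\A^{op}\otimes_{R_u}\A$.

\subsection{Hochschild homology and periodic cyclic homology}
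Let $P$ be an evenly graded commutative ring and $\A$ a dg $P$-algebra. We write $(\A/P)^\natural$ for the cyclic object $[n]\mapsto\A^{\otimes_P(n+1)}$ and $HH(\A/P)$ for its realization. This is an object with $S^1$-action in the derived $\infty$-category of $P$. The cohomology of $HH(\A/P)^{tS^1}$ is denoted $HP^*(\A/P)$. It is computed by $(CC_*(\A/P)((\tau)),b+\tau B)$, where $|\tau|=2$. Hochschild cohomology $HH^*(\A/P)$ is the graded endomorphism ring of $\A$ in the derived category of bimodules.

When $P=R_u$, the element $t=\tau/u$ has degree zero, and we set
\begin{equation}
H(\A)=HP^0(\A/R_u)\oplus HP^1(\A/R_u).
\end{equation}
This is an $R((t))$-module. If $\A$ is smooth and proper, its Hochschild chain and cochain complexes are perfect over $R_u$ and commute with base change.

\begin{lemma}\label{lem:base change}
Let $R$ be a Noetherian domain and let $\A$ be smooth and proper over $R$. After inverting a nonzero element of $R$, the module $H(\A)$ is finite free, and
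\begin{equation}
H(\A)\otimes_{R((t))}R'((t))\longrightarrow H(\A\otimes_RR')
\end{equation}
is an isomorphism for every $R$-algebra $R'$.
\end{lemma}
\begin{proof}
By generic freeness we may assume that Hochschild homology is finite free. For a cofibrant model of $\A$, the Hochschild complex is then homotopy equivalent to its cohomology. The perturbation lemma converges $t$-adically. It gives a homotopy equivalence between the periodic complex and a $\Z/2$-graded complex $E$ of finite free $R((t))$-modules, and its formulas commute with every base change $R\to R'$.

If the differential of $E$ has a nonzero entry, invert the leading coefficient of that entry. The entry becomes a unit of $R((t))$, and a contractible summand of rank two splits off. After finitely many such steps the differential of the remaining summand is zero.
\end{proof}

\subsection{The Gauss-Manin connection}
We use the description of Getzler's connection \cite{Get} by a filtration, as in \cite[Section 3]{PVV}. Let $k$ be $\Z$, $\Fp$ or $\C$, let $R$ be smooth over $k$, and put $P=R_u$. The commutative algebra $HH(P/k)$ has the Hochschild-Kostant-Rosenberg filtration, which is multiplicative and $S^1$-equivariant and has graded pieces $\Omega^i_P[i]$. Since
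\begin{equation}
HH(\A/P)\simeq HH(\A/k)\otimes_{HH(P/k)}P,
\end{equation}
the complex $HH(\A/k)$ acquires a filtration with graded pieces $HH(\A/P)\otimes_P\Omega^i_P[i]$. After taking $S^1$-Tate constructions, the first page of its spectral sequence is a dg module over $(\Omega^*_P((\tau)),\tau d)$. Its differential therefore has the form $\tau\nabla$ for an integrable connection $\nabla$ on $HP^*(\A/P)$ that commutes with $\tau$.

The construction is natural in $k$, $R$ and $\A$. It also defines $\nabla_\xi$ when $R$ is a field of characteristic zero and $\xi$ is any derivation of it, by composing the first connecting map with $\xi:\Omega^1_P\to P$. By naturality, the base change maps of Lemma \ref{lem:base change} are horizontal in all of these cases.

The variable $u$ is one of the coordinates of $P$. As $-u\partial_u(t)=t$, the operator
\begin{equation}
\nabla_{t\partial_t}:=\nabla_{-u\partial_u}
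\end{equation}
on $H(\A)$ is $R$-linear and satisfies the Leibniz rule for $t\partial_t$. It commutes with $\nabla_\xi$ for all derivations $\xi$ of $R$. This is the $t$-connection of \cite{KKP}. The chain-level normalization of \cite{Shk}\cite{Ch1} differs by a half-integer constant on the odd part, which affects neither regularity nor quasi-unipotence.

We will need the following description of a single direction. Let $Q=k[x]$ with $|x|$ even, and let $\Hq=HH(Q/k)$. The fiber of $\Hq\to Q$ is $Q\,dx[1]$. We thus have a connecting map of $S^1$-equivariant $\Hq$-modules
\begin{equation}\label{eq:partial}
\partial:Q\longrightarrow Q[2-|x|].
\end{equation}
Suppose that $R$ is \'etale over $k[x_1,\dots,x_n]$. Let $x$ be one of the variables $u,x_1,\dots,x_n$, and let $\kk$ be the polynomial ring on the others. Then $R_u$ is \'etale over $\kk[x]$, so
\begin{equation}\label{eq:one variable}
HH(\A/R_u)\simeq HH(\A/\kk[x])\simeq HH(\A/\kk)\otimes_{\Hq}Q.
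\end{equation}
The map $HH(\A/k)\to HH(\A/\kk)$ respects the filtrations. Hence $\tau\nabla_{\partial_x}$ is the map induced by $\mathrm{id}\otimes\partial$.

\subsection{Kodaira-Spencer classes}
Let $\xi$ be a homogeneous derivation of $P$. Choose a model of $\A$ for which $\xi$ lifts to a connection $\tilde\xi$ on the underlying graded module. The commutators of $\tilde\xi$ with the differential and with the product form a Hochschild cocycle, with components of lengths one and two. Its class $\kappa_\xi\in HH^{2+|\xi|}(\A/P)$ is the \emph{Kodaira-Spencer class}. It is independent of the choices, $P$-linear in $\xi$, and compatible with base change.

We write $\kappa_t=\kappa_{-u\partial_u}$. Up to a factor $\pm\frac12$, this is the class of the differential of the $\Z/2$-graded algebra. Over $\C((s))$ we write $\kappa_s=\kappa_{s\partial_s}$.

For an object $G$ of a triangulated category, let $\langle G\rangle_0$ consist of the summands of finite sums of shifts of $G$. Let $\langle G\rangle_m$ consist of the summands of extensions of an object of $\langle G\rangle_0$ by an object of $\langle G\rangle_{m-1}$. An algebra $\A$ is smooth exactly when $\A\in\langle\A^e\rangle_m$ for some $m$. The next lemma is the argument of \cite[Section 6.2.1]{Ch1}.

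\begin{lemma}\label{lem:ghost}
If $\A\in\langle\A^e\rangle_m$, then every product of $m+1$ Kodaira-Spencer classes is zero.
\end{lemma}
\begin{proof}
A Hochschild cocycle acts on $H^*(\A)$ as multiplication by its component of length zero. So each $\kappa_\xi$ is a ghost, that is, a bimodule map which is zero on cohomology. A ghost out of an object of $\langle\A^e\rangle_0$ vanishes. By induction on $m$, so does a composite of $m+1$ ghosts out of an object of $\langle\A^e\rangle_m$.
\end{proof}

\section{Cyclic powers}
In this section and the next, all rings are $\Fp$-algebras.

\subsection{The operation $\St$}
Let $\B$ be a dg $P$-algebra and $L$ a $\B$-bimodule, both K-flat over $P$. Consider the simplicial object
\begin{equation}\label{eq:cyclic power}
[n]\longmapsto(L\otimes_P\B^{\otimes_Pn})^{\otimes_Pp}.
\end{equation}
The $p$ blocks are arranged on a circle, and the $i$-th face multiplies the $i$-th entry of every block with the entry that follows it. The group $C_p$ acts by rotating the blocks. Let $\T(L)$ be the realization of \eqref{eq:cyclic power}.

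For $L=\B$, the object \eqref{eq:cyclic power} is the $p$-fold edgewise subdivision of $(\B/P)^\natural$. Edgewise subdivision preserves realizations, naturally and compatibly with products, and its $C_p$-action is the restriction of the circle action \cite[Section 1]{BHM}\cite[Appendix B]{NS}. Hence $\T(\B)\simeq HH(\B/P)$ as $C_p$-objects. Its use for cyclic homology in characteristic $p$ is due to Kaledin \cite{Kal}.

The functor $\T$ preserves quasi-isomorphisms, and $\T(L[2j])=\T(L)[2pj]$. A class $f\in HH^{2j}(\B/P)$ therefore gives an equivariant map $\T(f):HH(\B/P)\to HH(\B/P)[2pj]$. We write $\St(f)$ for the induced endomorphism of $H^*(HH(\B/P)^{tC_p})$.

\begin{lemma}\label{lem:St}
The map $f\mapsto\St(f)$ is additive and multiplicative, and $\St(a)=a^p$ for $a\in P$.
\end{lemma}
\begin{proof}
Multiplicativity holds because $\T$ is a functor, and the formula for scalars is visible in \eqref{eq:cyclic power}. The complex $\T(L\oplus L')$ is a direct sum indexed by the ways of choosing $L$ or $L'$ in each block. The group $C_p$ permutes the nonconstant choices freely, so their sum has zero Tate cohomology. Thus $\T(-)^{tC_p}$ preserves finite direct sums, and is therefore additive on morphisms.
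\end{proof}

Since \eqref{eq:cyclic power} is natural in $\B$ and $P$, the operation $\St$ is unchanged by a quasi-isomorphism of algebras and by restriction of scalars along an \'etale map.

For any complex $X$ over $\Fp$ with $S^1$-action, $X^{tC_p}$ is the cone of multiplication by $p=0$ on $X^{tS^1}$ \cite[Lemma IV.4.12]{NS}. So restriction gives an injection
\begin{equation}\label{eq:injection}
HP^*(\B/P)\hookrightarrow H^*(HH(\B/P)^{tC_p}).
\end{equation}

\subsection{A model with central Kodaira-Spencer class}
Let $Q=\Fp[x]$. Define a dg algebra over $\Fp[x,z,y]$ by
\begin{equation}
U=\Fp[x,z,y]\langle\epsilon,\eta\rangle/(\epsilon^2,\ \eta^2,\ \epsilon\eta+\eta\epsilon-1),\qquad d\epsilon=x-z,\qquad d\eta=y.
\end{equation}
Here $x,z,y$ are central, and
\begin{equation}
|z|=|x|,\qquad|\epsilon|=|x|-1,\qquad|\eta|=1-|x|,\qquad|y|=2-|x|.
\end{equation}
The algebra $U$ is the endomorphism algebra of the Koszul matrix factorization of $(x-z)y$, and $y$ is the corresponding Eisenbud operator \cite{Eis}.

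Let $U_0\subset U$ be the subalgebra generated by $x$, $z$ and $\epsilon$. As a complex, $U$ is the tensor product of $U_0$ with the Koszul complex of $y$ over $\Fp[y]$. So there are quasi-isomorphisms of dg $\Fp[x,z]$-algebras
\begin{equation}\label{eq:zigzag}
U\longleftarrow U_0\longrightarrow Q,
\end{equation}
where the second one sends $z$ to $x$ and $\epsilon$ to $0$.

Now let $\kk$ be an evenly graded commutative $\Fp$-algebra and $\A$ a K-flat dg algebra over $\kk[x]$. Put $\A_U=\A\otimes_QU$ and regard it as an algebra over $\kk[z]$. It has a finite filtration whose quotients are sums of shifts of $\A[z]$, so it is K-flat over $\kk[z]$. By \eqref{eq:zigzag}, the $\kk[z]$-algebra $\A_U$ is quasi-isomorphic to the $\kk[x]$-algebra $\A$, with $z$ corresponding to $x$.

\begin{lemma}\label{lem:central}
Under this identification, $\kappa_{\partial_x}$ is the class of the central element $y$, up to a sign that does not depend on $\A$ or on $|x|$.
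\end{lemma}
\begin{proof}
As a graded algebra, $\A_U$ is a polynomial ring in $z$ over a subalgebra. So $\partial_z$ lifts to a derivation of its product. The commutator $[\partial_z,d]$ is the derivation that sends $\epsilon$ to $-1$ and kills $\A$, $z$, $y$ and $\eta$. This derivation is $-[\eta,-]$. The Hochschild coboundary of the length zero cochain $\eta$ is $\pm d\eta\pm[\eta,-]$, and $d\eta=y$.
\end{proof}

\section{The $p$-curvature of a family}
The goal of this section is the following theorem. It assumes neither smoothness nor properness.

\begin{thm}\label{thm:p curvature}
There is a constant $c\in\Fp^\times$ with the following property. Let $R$ be \'etale over $\Fp[x_1,\dots,x_n]$, let $\A$ be a d$(\Z/2)$g algebra over $R$, and let $\xi$ be a homogeneous derivation of $R_u$. Then
\begin{equation}\label{eq:p curvature}
\tau^p\psi_\xi=c\cdot\St(\kappa_\xi)
\end{equation}
on $HP^*(\A/R_u)$, viewed as a subgroup of $C_p$-Tate cohomology by \eqref{eq:injection}.
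\end{thm}

We first record the consequence that will be used later. Let $\psi_0,\dots,\psi_n$ and $\kappa_0,\dots,\kappa_n$ be the $p$-curvatures and Kodaira-Spencer classes along $-u\partial_u,\partial_{x_1},\dots,\partial_{x_n}$. Thus $\psi_0=\nabla_{t\partial_t}^p-\nabla_{t\partial_t}$. For a polynomial $F$, let $F^{(p)}$ be obtained by raising its coefficients to the $p$-th power.

\begin{cor}\label{cor:relations mod p}
Let $F\in R[X_0,\dots,X_n]$ be homogeneous. If $F(\kappa_0,\dots,\kappa_n)=0$, then $F^{(p)}(\psi_0,\dots,\psi_n)=0$ on $H(\A)$.
\end{cor}
\begin{proof}
Let $m=\deg F$. By Theorem \ref{thm:p curvature} and Lemma \ref{lem:St},
\begin{equation*}
\tau^{pm}F^{(p)}(\psi_0,\dots,\psi_n)=c^m\,\St\big(F(\kappa_0,\dots,\kappa_n)\big)=0.\qedhere
\end{equation*}
\end{proof}

\subsection{The universal computation}
The cyclic object $(U/\Fp[z])^\natural$ is a module over the cyclic commutative algebra $(\Fp[x,y]/\Fp)^\natural$, and in particular over $(Q/\Fp)^\natural$. By \eqref{eq:zigzag}, there is an equivalence of $S^1$-equivariant $\Hq$-modules
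\begin{equation}\label{eq:universal module}
HH(U/\Fp[z])\simeq Q.
\end{equation}
On the edgewise subdivision of $(U/\Fp[z])^\natural$, multiply the first entry of each of the $p$ blocks by $y$. This is a simplicial map. It is $C_p$-equivariant and linear over the subdivision of $(Q/\Fp)^\natural$. Through \eqref{eq:universal module}, it defines a map of $C_p$-equivariant $\Hq$-modules
\begin{equation}
Y:Q\longrightarrow Q[p(2-|x|)].
\end{equation}

\begin{prop}\label{prop:universal}
There is $c_0\in\Fp^\times$, independent of $|x|$, such that $Y$ and $c_0\partial^p$ are homotopic as maps of $C_p$-equivariant $\Hq$-modules.
\end{prop}
\begin{proof}
Give $x,z,\epsilon$ weight $1$ and $y,\eta$ weight $-1$. All objects and maps above are then graded by weight, and we work in the weight-graded category. The maps $Y$ and $\partial^p$ have weight $-p$. Shifting the part of weight $w$ by $w|x|$ is a symmetric monoidal autoequivalence, because $|x|$ is even. We may therefore assume $|x|=0$.

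\textbf{Claim 1.} An equivariant $\Hq$-module map $Q\to Q[2p]$ of weight $-p$ is determined up to homotopy by its underlying non-equivariant class.

If we forget the circle action, $\Hq$ is the exterior algebra over $Q$ on the class $dx$, which has degree $-1$ and weight $1$. Hence
\begin{equation}\label{eq:ext}
\mathrm{Ext}^*_{\Hq}(Q,Q)=\Fp[x,\partial],
\end{equation}
where $\partial$ has degree $2$ and weight $-1$. The part of weight $-p$ has the basis $x^j\partial^{p+j}$ for $j\geq0$, in degrees $2p+2j$. So the complex of maps of weight $-p$ has no cohomology in degrees below $2p$. It follows that $H^{2p}$ of its $C_p$-homotopy fixed points injects into its own $H^{2p}$. This proves Claim 1.

Let $\bar y$ be the endomorphism of $HH(U/\Fp[z])$ given by the class $y$ in the cohomology of the commutative algebra $HH(\Fp[x,y]/\Fp)$. It is $\Hq$-linear, of degree $2$ and weight $-1$. By \eqref{eq:ext}, $\bar y=c_0\partial$ for some $c_0\in\Fp$.

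\textbf{Claim 2.} The constant $c_0$ is nonzero.

Put $\B=U/xU$. The $\Fp[z]$-algebra $\B$ is quasi-isomorphic to $\Fp$, and
\begin{equation}
HH(\B/\Fp[z])\simeq\Fp\otimes_{\Hq}HH(U/\Fp[z]).
\end{equation}
If $\bar y$ were zero, multiplication by $y$ would vanish on the cohomology of this complex. We compute in the normalized Hochschild complex, where $a\otimes d\epsilon=-a\otimes z=0$ for every $a\in\B$. The chain $1\otimes\epsilon$ is a cycle, and
\begin{equation}
b(\eta\otimes\epsilon)=y\otimes\epsilon\pm(\eta\epsilon+\epsilon\eta)=y\otimes\epsilon\pm1.
\end{equation}
So $y\cdot[1\otimes\epsilon]=\mp[1]$, which is nonzero in $HH_0(\Fp/\Fp[z])=\Fp$. This proves Claim 2.

Non-equivariantly, $Y$ is the composite of the multiplications by the $p$ elements $1\otimes\cdots\otimes y\otimes\cdots\otimes1$. These are $0$-simplices of the subdivision of $(\Fp[x,y]/\Fp)^\natural$, and each of them represents the class $y$. The underlying class of $Y$ is therefore $\bar y^p=c_0^p\partial^p=c_0\partial^p$. Claim 1 now gives the proposition.
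\end{proof}

\subsection{Proof of Theorem \ref{thm:p curvature}}
Both sides of \eqref{eq:p curvature} are additive in $\xi$, and both are multiplied by $a^p$ when $\xi$ is multiplied by $a$. It suffices to treat $\xi=\partial_x$, where $x$ is one of $u,x_1,\dots,x_n$. As in \eqref{eq:one variable}, we regard $\A$ as an algebra over $\kk[x]$.

Since $\partial_x^p=0$ on $R_u$, we have $\tau^p\psi_\xi=(\tau\nabla_{\partial_x})^p$. By Section 2.2, this operator is induced by $\mathrm{id}\otimes\partial^p$ on $HH(\A/\kk)\otimes_{\Hq}Q$.

For the other side, use the isomorphism of cyclic objects
\begin{equation}\label{eq:cyclic tensor}
(\A_U/\kk[z])^\natural\cong(\A/\kk)^\natural\otimes_{(Q/\Fp)^\natural}(U/\Fp[z])^\natural.
\end{equation}
The tensor product is taken levelwise, and it is derived by K-flatness. The same formula holds with $U_0$ or $Q$ in place of $U$, compatibly with \eqref{eq:zigzag}. Realization commutes with relative tensor products. So \eqref{eq:cyclic tensor} realizes to the second equivalence of \eqref{eq:one variable}.

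After subdividing \eqref{eq:cyclic tensor}, the map $\T(y)$ acts only on the second factor, where it is $Y$. By Lemma \ref{lem:central}, the operator $\St(\kappa_{\partial_x})$ is therefore induced by $\pm\,\mathrm{id}\otimes Y$. Proposition \ref{prop:universal} gives \eqref{eq:p curvature} with $c=\pm c_0^{-1}$.\qed

\section{Proof of Theorems \ref{thm:global} and \ref{thm:local}}
We use two known results to pass between characteristic zero and characteristic $p$.

\begin{thm}[To\"en]\label{thm:toen}
Let $\A$ be a smooth and proper d$(\Z/2)$g algebra over a field $K$. Then $\A\simeq\A_R\otimes_RK$ for a finitely generated subring $R\subset K$ and a smooth and proper d$(\Z/2)$g algebra $\A_R$ over $R$.
\end{thm}
The $\Z$-graded statement is in \cite{To}. The formation of smooth and proper algebras commutes more generally with filtered colimits of $E_\infty$-rings, and one applies this to $K_u=\operatorname{colim}R_u$; see \cite[Theorem 5.2]{Ch1} and its proof.

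\begin{thm}[Katz]\label{thm:katz}
Let $R$ be a finitely generated domain with fraction field $K_0$ of characteristic zero.
\begin{enumerate}[label=\roman*)]
\item Consider a finite free $R((t))$-module with a connection in $t$. If its $p$-curvature is nilpotent modulo every maximal ideal of $R$, then over $K_0((t))$ it is regular singular with rational exponents.
\item Suppose $R$ is smooth over $\Z$, and consider a finite free $R$-module with an integrable connection. If its $p$-curvatures are nilpotent modulo every prime $p$, then on $\Spec(R\otimes_\Z\C)$ it is regular and quasi-unipotent.
\end{enumerate}
\end{thm}
Part (ii) is \cite[Theorem 13.0]{Ka}, applied to the pullback to each curve. Part (i) is its formal version \cite[Theorem 5.3]{Ch1}.

\subsection{An integral model for the nearby cycles}
\begin{prop}\label{prop:model}
Let $\A$ be a smooth and proper d$(\Z/2)$g algebra over a field $K$ of characteristic zero. One can choose $\A_R$ in Theorem \ref{thm:toen} with $R$ \'etale over $\Z[x_1,\dots,x_n]$, and a finite free $R$-module $V_R$ with an integrable connection and a horizontal endomorphism $M$, so that the following hold.
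\begin{enumerate}[label=(\alph*)]
\item The eigenvalues of $M$ lie in $\Q\cap[0,1)$, and $H(\A)\cong(V_R\otimes_RK)((t))$. Under this isomorphism $\nabla_{t\partial_t}=t\partial_t+M$, and $\nabla_\xi$ is induced by the connection of $V_R$ for every derivation $\xi$ of $K$.
\item Let $F\in R[X_0,\dots,X_n]$ be homogeneous with $F(\kappa_0,\dots,\kappa_n)=0$ in $HH^*(\A_R/R_u)$. Then for every prime $p$,
\begin{equation}
F^{(p)}(M^p-M,\psi_1,\dots,\psi_n)=0\quad\text{on }V_R/pV_R.
\end{equation}
\item On $X=\Spec(R\otimes_\Z\C)$, the bundle $V_X$ defined by $V_R$ is regular and quasi-unipotent.
\end{enumerate}
These properties persist when a nonzero element of $R$ is inverted.
\end{prop}
\begin{proof}
Choose $\A_R$ by Theorem \ref{thm:toen}. After localizing, $R$ is \'etale over $\Z[x_1,\dots,x_n]$ and Lemma \ref{lem:base change} applies. Put $H_R=H(\A_R)$. For every $p$ we have $H_R/p=H(\A_R\otimes\Fp)$ as modules with connection. So Corollary \ref{cor:relations mod p} applies to $H_R/p$.

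By Lemma \ref{lem:ghost}, the class $\kappa_0$ is nilpotent, and hence so is $\psi_0$ for every $p$. Theorem \ref{thm:katz}(i) shows that $H_0=H_R\otimes_{R((t))}K_0((t))$ is regular singular with rational exponents, where $K_0=\mathrm{Frac}(R)$. By the formal classification of regular singular connections,
\begin{equation}
H_0=V_0((t)),
\end{equation}
where $V_0$ is the sum of the generalized eigenspaces of $\nabla_{t\partial_t}$ for the eigenvalues in $\Q\cap[0,1)$. The operators $\nabla_{\partial_{x_i}}$ commute with $\nabla_{t\partial_t}$, so they preserve $V_0$. They therefore preserve the lattice $\Lambda=V_0[[t]]$.

The vectors of $V_0$ may have unbounded denominators, so we work with $\Lambda/t\Lambda$ instead. Write a basis of $V_0$ in terms of a basis of $H_R$, and truncate the coefficients at a high power of $t$. This gives a basis of $\Lambda$ whose coordinates are Laurent polynomials. After localizing $R$, the matrix of these coordinates has entries in $R[t^{\pm1}]$ and its determinant has an invertible leading coefficient. The new vectors are then also a basis of $H_R$.

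In this basis, the matrices of $\nabla_{t\partial_t}$ and of the $\nabla_{\partial_{x_i}}$ have entries in
\begin{equation}
R((t))\cap K_0[[t]]=R[[t]].
\end{equation}
So its $R[[t]]$-span $\Lambda_R$ is stable under all of these operators. Define $V_R=\Lambda_R/t\Lambda_R$ with the induced connection, and let $M$ be the endomorphism induced by $\nabla_{t\partial_t}$. Then $V_R\otimes_RK_0=\Lambda/t\Lambda\cong V_0$, and base change to $K$ gives (a).

The lattice $\Lambda_R/p\subset H_R/p$ is stable under the connection. On its quotient $V_R/p$, the operator $\psi_0$ induces $M^p-M$, and $\psi_1,\dots,\psi_n$ induce the $p$-curvatures of $V_R/p$. So (b) follows from Corollary \ref{cor:relations mod p}.

By Lemma \ref{lem:ghost}, statement (b) applies to all monomials of sufficiently large degree. Theorem \ref{thm:katz}(ii) then gives (c). The same arguments apply after any further localization of $R$.
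\end{proof}

\subsection{Families over a variety}
\begin{proof}[Proof of Theorem \ref{thm:global}]
Write $\mathcal{O}=\mathcal{O}(S)$ and $K=\C(S)$. Let $\A$ be an algebra Morita equivalent to $\Cat$, and put $H=H(\A)$ and $H_K=H(\A\otimes_{\mathcal{O}}K)$.

\textbf{Claim.} The module $H$ is finitely generated and torsion-free over $\mathcal{O}((t))$, and $H\otimes_{\mathcal{O}((t))}K((t))=H_K$.

Negative cyclic homology is a derived $t$-complete $\mathcal{O}[[t]]$-module whose quotient by $t$ embeds in Hochschild homology. So it is finitely generated, and $H$ is obtained from it by inverting $t$. The ring $K[[t]]$ is flat over $\mathcal{O}[[t]]$. The cone of the base change map on negative cyclic complexes thus has finitely generated cohomology over $K[[t]]$. It is acyclic modulo $t$, and therefore acyclic.

The torsion submodule of $H$ is stable under $\nabla$. So its annihilator is a nonzero ideal of $\mathcal{O}((t))$ that is stable under vector fields on $S$. The leading coefficients of its elements, together with $0$, form a nonzero ideal of $\mathcal{O}$ that is stable under vector fields. Since $S$ is smooth and connected, this is the unit ideal. The annihilator therefore contains a unit, which proves the claim.

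By Proposition \ref{prop:model}, we have $H_K=V_K((t))$ with $V_K=V_R\otimes_RK$. Put
\begin{equation}
\Lambda_S=H\cap V_K[[t]].
\end{equation}
Then $H=\Lambda_S[t^{-1}]$, and $\Lambda_S$ is stable under $\nabla_{t\partial_t}$ and all $\nabla_\xi$. Embed $H$ in a free module $\mathcal{O}((t))^r$ of the same rank. Then $\Lambda_S\subset t^{-a}\mathcal{O}[[t]]^r$ for some $a$, so $\Lambda_S$ is finitely generated over $\mathcal{O}[[t]]$.

Let $\chi$ be the characteristic polynomial of $M$, which has rational coefficients. The operator $\chi(\nabla_{t\partial_t})$ maps $\Lambda_S$ into $t\Lambda_S$. It is invertible on $t^j\Lambda_S/t^{j+1}\Lambda_S$ for $j\geq1$, because $\chi(\lambda+j)$ and $\chi(\lambda)$ are coprime in $\Q[\lambda]$. Its kernel $V\subset\Lambda_S$ therefore maps isomorphically onto $\Lambda_S/t\Lambda_S$.

Thus $V$ is a finitely generated $\mathcal{O}$-submodule of $V_K$ that is stable under all $\nabla_\xi$. A coherent module with connection in characteristic zero is locally free. The map $V[[t]]\to\Lambda_S$ is injective, and it is surjective by Nakayama's lemma. Hence $H=V((t))$.

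Finally, the inclusion $R\subset K$ defines a morphism from a dense open subset of $S$ to $X$. On a smaller dense open subset, $V$ is the pullback of $V_X$. Regularity and rationality of exponents can be checked at the generic points of the boundary of a normal crossings compactification of $S$ \cite[Chapter II, Sections 4 and 5]{Del}. So they follow from Proposition \ref{prop:model}(c).
\end{proof}

\subsection{Families over the formal punctured disk}
\begin{proof}[Proof of Theorem \ref{thm:local}]
Apply Proposition \ref{prop:model} with $K=\C((s))$. The inclusion $R\subset K$ defines an arc $\gamma:\Spec\C((s))\to X$, and $H(\Cat)=(\gamma^*V_X)((t))$.

Choose a smooth compactification $\overline X$ of $X$ with simple normal crossings boundary $D$. Let $\overline V$ be Deligne's logarithmic extension of $V_X$ whose residues have eigenvalues in $\Q\cap[0,1)$ \cite[II.5.4]{Del}. By functoriality, $M$ extends to $\overline V$. The arc extends to $\Spec\C[[s]]\to\overline X$; let $o$ be the image of the closed point.

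Choose local coordinates $z_1,\dots,z_n$ at $o$ with $D=\{z_1\cdots z_l=0\}$, where $l=0$ is allowed. By the construction of $\overline V$, there is a frame over the completed local ring at $o$ in which
\begin{equation}
\nabla=d+\sum_{j=1}^l\rho_j\frac{dz_j}{z_j},\qquad M=M_t.
\end{equation}
Here $\rho_1,\dots,\rho_l$ and $M_t$ are commuting constant matrices with rational eigenvalues.

For $j\leq l$, write $\gamma^*z_j=a_js^{m_j}e^{g_j}$ with $a_j\in\C^\times$ and $g_j\in s\C[[s]]$. Pull the frame back along $\gamma$ and multiply it by $\exp(-\sum_jg_j\rho_j)$. In the resulting basis, \eqref{eq:normal form} holds with
\begin{equation}\label{eq:Ms}
M_s=\sum_{j=1}^lm_j\rho_j.
\end{equation}
This matrix commutes with $M_t$ and has rational eigenvalues.
\end{proof}

\section{Further applications}
\subsection{Specialization of Kodaira-Spencer relations}
We first note that the statement of Theorem \ref{thm:relations} does not depend on the basis in Theorem \ref{thm:local}. Let $W\subset H(\Cat)$ be the union of the finite-dimensional $\C$-subspaces stable under both $\nabla_{t\partial_t}$ and $\nabla_{s\partial_s}$. Then $W$ is the $\C[s^{\pm1},t^{\pm1}]$-span of any such basis, and $N_t$ and $N_s$ are the nilpotent parts of the two operators on $W$.

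\begin{proof}[Proof of Theorem \ref{thm:relations}]
We keep the notation of Section 5.3, and put $m=\deg F$. Let $E=RX_0\oplus\mathrm{Der}(R)$, and let $I$ be the kernel of the map
\begin{equation}
\Sym^mE\longrightarrow HH^{2m}(\A_R/R_u)
\end{equation}
induced by $X_0\mapsto\kappa_t$ and $\xi\mapsto\kappa_\xi$. We may localize $R$ at the outset so that $\Sym^mE/I$ is free. Since $K$ is flat over $R$, the hypothesis says that
\begin{equation}\label{eq:relation on arc}
F\big(X_0,\gamma_*(s\partial_s)\big)\in I\otimes_RK=\gamma^*I.
\end{equation}

We now take the limit of this relation at $s=0$. Extend $E$ over $\overline X$ to the bundle $\overline E=\mathcal{O}X_0\oplus T_{\overline X}(-\log D)$. The subbundle $I$ defines a section over $X$ of a Grassmann bundle of $\Sym^m\overline E$. Let $\pi:Z\to\overline X$ be the closure of that section. Then $I$ extends to a subbundle $\overline I\subset\pi^*\Sym^m\overline E$. The arc lifts to $\Spec\C[[s]]\to Z$; let $w\in\pi^{-1}(o)$ be the image of the closed point.

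The vector $\gamma_*(s\partial_s)$ is regular at $s=0$ as a logarithmic vector field. Its value there is $\sum_{j\leq l}m_j\xi_j$, where $\xi_j=z_j\partial_{z_j}$. As $\overline I$ is a subbundle, \eqref{eq:relation on arc} gives
\begin{equation}\label{eq:limit relation}
F_0\Big(X_0,\sum_{j\leq l}m_j\xi_j\Big)\in\overline I_w\subset\Sym^m\overline E_o.
\end{equation}

Choose a finitely generated subring $\mathcal{R}\subset\C$ over which the following are defined: the pair $(\overline X,D)$, the logarithmic connection $\overline V$ with $M$, the pair $(Z,w)$, the coordinates $z_j$, the polynomial $F_0$, and the Jordan decompositions of the $\rho_j$ and of $M_t$ on $\overline V_o$. After localizing $\mathcal{R}$, we may assume that:
\begin{itemize}
\item the fibers of $(\overline X,D)$ are smooth pairs with simple normal crossings;
\item the fibers of $Z$ are reduced, and the fibers of $X$ are dense in them;
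\item the semisimple parts of the $\rho_j$ and of $M_t$ are diagonalizable over $\mathcal{R}$;
\item every prime $p\leq\operatorname{rank}V_R$ is invertible in $\mathcal{R}$.
\end{itemize}

Reduce along a homomorphism $\mathcal{R}\to\Fp$. The fiber of $X$ is $\Spec R/p$. The $p$-curvature of $\overline V$ along a logarithmic vector field is regular on $\overline X$. Together with $X_0\mapsto M^p-M$, it defines a linear map
\begin{equation}
\Psi:\mathrm{Fr}^*\Sym^m\overline E\longrightarrow\mathcal{E}nd(\overline V),
\end{equation}
where $\mathrm{Fr}$ is the absolute Frobenius. By Proposition \ref{prop:model}(b), $\Psi$ vanishes on $\mathrm{Fr}^*I$ over $X$. By density, $\pi^*\Psi$ vanishes on $\mathrm{Fr}^*\overline I$ over $Z$. The point $w$ is rational over $\Fp$, so Frobenius acts trivially on its residue field. Hence $\Psi_o$ kills the element \eqref{eq:limit relation}.

Let $\nu_j$ be the nilpotent part of $\rho_j$. Since $\xi_j^p=\xi_j$, the value of $\psi_{\xi_j}$ at $o$ is $\rho_j^p-\rho_j$. This equals $-\nu_j$, because the eigenvalues of $\rho_j$ lie in $\Fp$ and $\nu_j^p=0$. In the same way $M_t^p-M_t=-N_t$. By \eqref{eq:Ms} we have $N_s=\sum_jm_j\nu_j$. As $F_0$ is homogeneous, we conclude that the matrix $F_0(N_t,N_s)$ maps to zero under every homomorphism $\mathcal{R}\to\Fp$, for every $p$.

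No nonzero element $a\in\mathcal{R}$ has this property. Indeed, $\mathcal{R}[a^{-1}]$ admits a homomorphism to a number field, and infinitely many primes split completely in that field. Therefore $F_0(N_t,N_s)=0$.
\end{proof}

\begin{rmk}
Theorem \ref{thm:relations} gives more than bounds on Jordan blocks. Suppose for example that $\kappa_s=f\kappa_t$ with $f\in\C((s))$. If $f$ is regular at $0$, then $N_s=f(0)N_t$. If $f$ has a pole, the relation $f^{-1}\kappa_s-\kappa_t=0$ gives $N_t=0$, so the monodromy in $t$ is finite.
\end{rmk}

\subsection{Monodromy and diagonal dimension}
For a smooth algebra $\A$ over a field, the \emph{diagonal dimension} $\mathrm{Ddim}(\A)$ is the least $m$ such that $\A\in\langle G'\boxtimes G\rangle_m$ for some $G\in\mathrm{Perf}(\A)$ and $G'\in\mathrm{Perf}(\A^{op})$ \cite{BF}. It is a Morita invariant.

\begin{proof}[Proof of Corollary \ref{cor:ddim}]
Let $\A$ be Morita equivalent to $\Cat$, let $m=\mathrm{Ddim}(\A)$, and choose $G$ and $G'$ as in the definition. Following \cite[Section 6.2.1]{Ch1}, let $\B$ be the endomorphism algebra of the generator $\A\oplus G\oplus(G')^\vee$. The Morita equivalence between $\A$ and $\B$ carries $G'\boxtimes G$ to a summand of $\B^e$. Hence $\B\in\langle\B^e\rangle_m$.

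By Lemma \ref{lem:ghost}, we have $\kappa_t^a\kappa_s^b=0$ in $HH^*(\B)$ for $a+b>m$. Now apply Theorem \ref{thm:relations} to $\B$ and $F=X_0^aX_1^b$.
\end{proof}

\begin{thebibliography}{BHM}
\bibitem[BF]{BF} M. Ballard and D. Favero, \emph{Hochschild dimensions of tilting objects}, Int. Math. Res. Not. (2012).
\bibitem[BHM]{BHM} M. B\"okstedt, W.-C. Hsiang and I. Madsen, \emph{The cyclotomic trace and algebraic K-theory of spaces}, Invent. Math. 111 (1993).
\bibitem[Ch1]{Ch1} Z. Chen, \emph{$p$-curvature in non-commutative Hodge theory and the Kontsevich-Soibelman operad}, arXiv:2609.26765.
\bibitem[Ch2]{Ch2} Z. Chen, \emph{Quantum Steenrod operations and Fukaya categories}, preprint (2024).
\bibitem[Del]{Del} P. Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163 (1970).
\bibitem[Eis]{Eis} D. Eisenbud, \emph{Homological algebra on a complete intersection, with an application to group representations}, Trans. Amer. Math. Soc. 260 (1980).
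\bibitem[Get]{Get} E. Getzler, \emph{Cartan homotopy formulas and the Gauss-Manin connection in cyclic homology}, Israel Math. Conf. Proc. 7 (1993).
\bibitem[Kal]{Kal} D. Kaledin, \emph{Non-commutative Hodge-to-de Rham degeneration via the method of Deligne-Illusie}, Pure Appl. Math. Q. 4 (2008).
\bibitem[Ka1]{Ka} N. Katz, \emph{Nilpotent connections and the monodromy theorem: applications of a result of Turrittin}, Publ. Math. IH\'ES 39 (1970).
\bibitem[Ka2]{Ka2} N. Katz, \emph{Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration)}, Invent. Math. 18 (1972).
\bibitem[KKP]{KKP} L. Katzarkov, M. Kontsevich and T. Pantev, \emph{Hodge theoretic aspects of mirror symmetry}, Proc. Sympos. Pure Math. 78 (2008).
\bibitem[Lan]{Lan} A. Landman, \emph{On the Picard-Lefschetz transformation for algebraic manifolds acquiring general singularities}, Trans. Amer. Math. Soc. 181 (1973).
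\bibitem[Lee]{Lee} J. H. Lee, \emph{Quantum Steenrod operations of symplectic resolutions}, preprint (2023).
\bibitem[NS]{NS} T. Nikolaus and P. Scholze, \emph{On topological cyclic homology}, Acta Math. 221 (2018).
\bibitem[PVV]{PVV} A. Petrov, D. Vaintrob and V. Vologodsky, \emph{The Gauss-Manin connection on the periodic cyclic homology}, Selecta Math. 24 (2018).
\bibitem[PS]{PS} D. Pomerleano and P. Seidel, \emph{The quantum connection and its mod $p$ reduction}, arXiv:2606.28256.
\bibitem[Rez]{Rez} S. Rezchikov, \emph{Noncommutative Cartier formulae}, arXiv:2607.05360.
\bibitem[Sch]{Sch} J. Scherk, \emph{On the monodromy theorem for isolated hypersurface singularities}, Invent. Math. 58 (1980).
\bibitem[Shk]{Shk} D. Shklyarov, \emph{Non-commutative Hodge structures: towards matching categorical and geometric examples}, Trans. Amer. Math. Soc. 366 (2014).
\bibitem[To]{To} B. To\"en, \emph{Anneaux de d\'efinition des dg-alg\`ebres propres et lisses}, Bull. Lond. Math. Soc. 40 (2008).
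\end{thebibliography}
\end{document}
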